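\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[section]
\newtheorem*{tmS}{Shkalikov's Theorem}
\newtheorem*{tmM}{Main Theorem}
\newtheorem{lem}[tm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[tm]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\C}{\mathbb C}
\newcommand{\ka}{\varkappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}

\title[Invariant subspaces under a sharp growth condition]{Dissipative operators in a Krein space. Invariant subspaces under a sharp growth condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
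\begin{abstract}
With a maximal dissipative operator $A$ in a Krein space we associate numbers $\ka_n(A)\ge1$. If the Cayley transform of $A$ is $J$-unitary, they are the essential norms of its powers. The compactness hypotheses of Pontryagin, Krein, Langer, Azizov and Shkalikov all give $\ka_n(A)\equiv1$. We prove that $A$ has a maximal nonnegative invariant subspace whenever these numbers are bounded. No matrix representation is required. Under a resolvent estimate on nonnegative vectors, the spectrum of the restriction can be placed in the closed left half-plane. Boundedness is the exact threshold: for every growth rate tending to infinity, however slowly, we construct a bounded operator that obeys this rate and has no maximal nonnegative invariant subspace.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cH=\cH^+\oplus\cH^-$ be a separable Hilbert space, $P_\pm$ the orthogonal projections onto $\cH^\pm$, and $J=P_+-P_-$. The form $[x,y]=(Jx,y)$ makes $\cH$ a Krein space. We write $x_\pm=P_\pm x$ and $A^c=JA^*J$. The symbols $\perp$ and $[\perp]$ denote orthogonality in the two products. A vector is nonnegative if $[x,x]\ge0$. The maximal nonnegative subspaces are the graphs of the contractions $K:\cH^+\to\cH^-$. The graph of an operator $Q:\cH^-\to\cH^+$ with $\|Q\|<1$ is the negative part of another canonical decomposition, and this decomposition defines an equivalent norm. For these facts see \cite{AI}.

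A densely defined operator $A$ is \emph{dissipative} if $\Re[Au,u]\le0$ on $\cD(A)$. It is \emph{$m$-dissipative} if it has no proper dissipative extension or, equivalently, if $JA-t$ is surjective for $t>0$. Then $A$ is closed and $A^c$ is also $m$-dissipative. As in \cite{Sh}, a closed subspace $\cL$ is \emph{invariant} if $\cL\cap\cD(A)$ is dense in $\cL$ and is mapped by $A$ into $\cL$.

Pontryagin found maximal nonnegative invariant subspaces for $J$-selfadjoint operators when $\dim\cH^+<\infty$. Krein, Langer and Azizov passed to dissipative operators and replaced finite dimension by compactness of a corner of the operator, assuming $\cH^+\subset\cD(A)$; the history is described in \cite{AI,KST,Sh}. The latter assumption was removed in \cite{Sh}.

\begin{tmS}
Let $A=(A_{jk})_{j,k=1}^2$ be dissipative on a dense domain $\cD^+\oplus\cD^-$, where $\cD^\pm\subset\cH^\pm$. Suppose that, for $\Re\mu<0$,
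\begin{itemize}
\item[(i)] $-A_{22}$ is $m$-dissipative in the Hilbert space $\cH^-$;
\item[(ii)] $(A_{22}-\mu)^{-1}A_{21}$ is bounded;
\item[(iii)] $G(\mu)=A_{12}(A_{22}-\mu)^{-1}$ is compact.
\end{itemize}
Then $\overline A$ has a maximal nonnegative invariant subspace. If $\overline A$ is $m$-dissipative, the subspace can be chosen so that the spectrum of the restriction lies in the closed left half-plane.
\end{tmS}

Operator matrices with unbounded entries were studied further by Azizov and Gridneva \cite{AG} and by Langer and Tretter \cite{LT}. Pyatkov \cite{Py} obtained results of another kind, using interpolation conditions for operators without spectrum on the imaginary axis.

\emph{Our aim is to replace the compactness hypothesis by a growth condition and to find exactly how much growth is admissible.} Let $A$ be $m$-dissipative and $t>0$. For $u\in\cD(A)$ put $x=(A-t)u$ and $y=(A+t)u$. Then $[y,y]\le[x,x]$ and $(JA-t)u=x_+-y_-$. Hence the set $T$ of all such pairs $(x,y)$, the Cayley transform of $A$, is described by
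\begin{equation}\label{W}
y_+=ax_++by_-,\qquad x_-=cx_++dy_-,\qquad
W=\begin{pmatrix}a&b\\c&d\end{pmatrix},
\end{equation}
where $W$ is a contraction in $\cH$. We take $t=1$ unless a subscript $t$ is shown. If $\|Q\|<1$, the relation $T$ carries the graph of $Q:\cH^-\to\cH^+$ onto the graph of the contraction
\[
\Psi(Q)=b+aQ(1-cQ)^{-1}d .
\]
The same formula defines a map modulo compact operators. In the quotient space put $q_0=0$, $q_{n+1}=\Psi(q_n)$, and
\[
\ka_n(A)=\Bigl(\frac{1+\|q_n\|}{1-\|q_n\|}\Bigr)^{1/2}.
\]
If $\|q_n\|=1$, this number and all later ones are set equal to $\infty$. When $T$ is a $J$-unitary operator, the polar decomposition of $T^n$ shows that $\ka_n(A)=\|T^n\|_{\rm ess}$. Under the hypotheses of the theorem above, with $\overline A$ maximal, $b$ is compact and $\ka_n(\overline A)\equiv1$ (Remark~\ref{r1}).

\begin{tmM}
Let $1<\gamma_1\le\gamma_2\le\cdots$ be real numbers. The following statements are equivalent:
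\begin{itemize}
\item[(a)] every $m$-dissipative operator $A$ in a separable Krein space with $\ka_n(A)\le\gamma_n$ for all $n$ has a maximal nonnegative invariant subspace;
\item[(b)] $\sup_n\gamma_n<\infty$.
\end{itemize}
\end{tmM}

In Section 2 we prove that (b) implies (a), together with the assertion on the spectrum. The closest earlier use of a bounded orbit is the fixed point theorem of Ostrovskii, Shulman and Turowska \cite{OST}, which concerns groups of $J$-unitary operators in Pontryagin spaces.

The converse is proved in Section 3. We construct a commuting family of $J$-selfadjoint projections with no common maximal nonnegative invariant subspace. Thus the question of Phillips \cite{Ph} on commutative algebras has a negative answer even for algebras generated by such projections. Two devices are adapted from the 2026 counterexample to the invariant subspace problem, due to Claude (Anthropic) and presented in \cite{Ba,Tao}: cancellation of power sums, and localization on coordinates of an infinite tensor product. That construction excludes all invariant subspaces. Ours must work in the presence of many spectral projections, and it ends with a probabilistic argument.

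\section{Existence of invariant subspaces}

\begin{tm}\label{t1}
Let $A$ be $m$-dissipative and $\sup_n\ka_n(A)<\infty$. Then $A$ has a maximal nonnegative invariant subspace $\cL$. Suppose also that, for some $C$ and an unbounded set of $t>0$,
\begin{equation}\label{R}
t\|u\|\le C\|(A-t)u\|\qquad\text{whenever }u\in\cD(A),\ [u,u]\ge0 .
\end{equation}
Then $\cL$ can be chosen so that $\sigma(A|_{\cL})$ lies in the closed left half-plane.
\end{tm}

We need three lemmas. The first two use the Earle--Hamilton theorem \cite{EH}: a holomorphic map of the open unit ball of a Banach space into the ball of radius $s<1$ has a unique fixed point, and the iterates of $0$ converge to it at a rate depending only on $s$. The first lemma combines Sz.-Nagy's averaging with gluing by a quasicentral approximate unit, a technique from the theory of extensions \cite{Ar,MT}.

\begin{lem}\label{l1}
If $\ka=\sup_n\ka_n(A)<\infty$, there is a canonical decomposition of $\cH$ for which the operator $b$ in \eqref{W} is compact.
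\end{lem}

\begin{proof}
\emph{Step 1.} Represent the Calkin algebra faithfully and unitally in a Hilbert space $\mathcal K$. The images of $J$ and $W$ make $\mathcal K$ a Krein space with a relation $T$ as in \eqref{W}. Let $\mathcal N_n\subset\mathcal K$ be the graph of $q_n$, and let $\|\cdot\|_n$ be the norm of the corresponding canonical decomposition. Then
\[
\ka^{-1}\|x\|\le\|x\|_n\le\ka\|x\|,\qquad
\|x\|_n^2+[x,x]=2\sup_{v\in\mathcal N_n}[x+v,x+v].
\]
Since $\mathcal N_{n+1}=T\mathcal N_n$, we get $\|y\|_{n+1}^2+[y,y]\le\|x\|_n^2+[x,x]$ for $(x,y)\in T$. Take a Banach limit and put
\[
\Lambda(x)=\operatorname{LIM}\|x\|_n^2+\ka^2[x,x].
\]
This quadratic form satisfies $\Lambda(y)\le\Lambda(x)$ on $T$. It is nonnegative on $\mathcal K^+$ and nonpositive on $\mathcal K^-$. Moreover, $\Lambda(x)\le0$ implies $[x,x]\le-\ka^{-4}\|x\|^2$. Let $\mathcal C$ be the set of classes $q$ on whose graphs $\Lambda\le0$. It follows that $\mathcal C$ is closed and convex, contains $0$, lies in a ball of radius $\rho<1$, and is mapped into itself by $\Psi$.

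\emph{Step 2.} For $0\le s<1$ let $Q(s)=\lim_n(s\Psi)^n(0)$ be the fixed point of $s\Psi$ among operators $\cH^-\to\cH^+$. It is norm continuous in $s$, and its class belongs to $\mathcal C$. Multiply $Q(s)$ on the right by the function $\min(1,\rho/r)$ of $r=|Q(s)|$. This preserves continuity and the class, and reduces the norm to at most $\rho$. Sampling the resulting path as $s\to1$, we obtain operators $Q_k$ with
\[
\|Q_k\|\le\rho,\qquad \|Q_{k+1}-Q_k\|\to0,\qquad \|\Delta_k\|_{\rm ess}\to0,
\]
where $\Delta_k=\Psi(Q_k)-Q_k$.

\emph{Step 3.} Take finite rank orthogonal projections commuting with $J$ and increasing to $1$. Convex combinations of arbitrarily late terms can be made to commute with finitely many given operators to any accuracy \cite{Ar}. We can therefore choose successively finite rank operators $0=e_1\le e_2\le\cdots$, commuting with $J$ and tending strongly to $1$, such that $e_{k+1}e_k=e_k$ and the operators $f_k=(e_{k+1}-e_k)^{1/2}$ satisfy
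\[
\sum_k\|f_kW-Wf_k\|<\infty,\qquad \|f_kQ_k-Q_kf_k\|\to0,\qquad \|\Delta_kf_k\|\to0 .
\]
The map $Vx=(f_kx)_k$ is an isometry of $\cH$ into $\ell^2(\cH)$. The projection $VV^*=(f_kf_l)$ is tridiagonal with finite rank entries, so it commutes with $\bigoplus W$ and $\bigoplus Q_k$ modulo compact operators. Hence $X\mapsto V^*XV$ is multiplicative modulo compact operators on the algebra generated by these two operators and $\bigoplus J$. Also $V^*(\bigoplus W)V-W$ is compact.

Put $Q=V^*(\bigoplus Q_k)V$. Then $\|Q\|\le\rho$, and $\Psi(Q)-Q$ differs by a compact operator from $\sum f_k\Delta_kf_k$. This sum is compact: its terms have finite rank and tend to zero, and those with indices of equal parity have orthogonal supports. Thus $T$ carries the graph of $Q$ onto the graph of a compact perturbation of $Q$. Take the graph of $Q$ as the new $\cH^-$. The new $b$, whose graph is $T\cH^-$, is compact.
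\end{proof}

The next lemma follows Krein's fixed point scheme. The analytic Fredholm theorem is used as in \cite{Sh}.

\begin{lem}\label{l2}
If $b$ is compact and \eqref{R} holds, then $A$ has a maximal nonnegative invariant subspace $\cL$ with $\sigma(A|_\cL)\subset\{\Re\la\le0\}$.
\end{lem}

\begin{proof}
If $P_+(A-t)u=0$, then \eqref{W} gives
\[
(t+1-(t-1)a)u_+=bP_-(A+1)u .
\]
The operator on the left is invertible, so $b_t$ is compact for every $t>0$. After rescaling $A$ we may assume that \eqref{R} holds for $t=1$. Then $\|b\|<1$. Indeed, otherwise $\|by_-\|=\|y_-\|$ for some $y_-\ne0$. Taking $x_+=0$ in \eqref{W}, we get $x=0$, and $u=y/2$ is a neutral vector in $\ker(A-1)$.

For a contraction $K:\cH^+\to\cH^-$ put $Z_K=(1-bK)^{-1}a$ and $\Phi(K)=c+dKZ_K$. By \eqref{W}, for $v\in\cH^+$ the pair $(v+\Phi(K)v,\ Z_Kv+KZ_Kv)$ belongs to $T$. Consequently
\begin{equation}\label{Z}
Z_K^*(1-K^*K)Z_K\le1-\Phi(K)^*\Phi(K).
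\end{equation}
In particular $\|\Phi(K)\|\le1$, and for $0<r<1$ there is a solution of $K_r=r\Phi(K_r)$. By \eqref{Z}, $Z_{K_r}$ is a contraction in an equivalent norm. Let $K_r\to K$ weakly along a sequence $r\to1$. Then $bK_r\to bK$ and $Z_{K_r}\to Z_K$ strongly, and so $K=\Phi(K)$.

Write $b=b_1b_2$ with compact factors. For $|\zeta|>1$, the operator $\zeta-Z_K$ is invertible if and only if
\[
D_K(\zeta)=1-\zeta b_2K(\zeta-a)^{-1}b_1
\]
is invertible. This holds for large $\zeta$, hence outside a discrete set. The functions $D_{K_r}$ are everywhere invertible and converge to $D_K$ in norm, locally uniformly. The maximum principle for $D_{K_r}^{-1}$ on small circles shows that the discrete set is empty. Thus $\sigma(Z_K)$ lies in the closed unit disc.

Let $\cL$ be the graph of $K$, and let $Z$ be the operator in $\cL$ corresponding to $Z_K$. Its graph is contained in $T$. Hence $R=(Z-1)/2$ maps $\cL$ into $\cL\cap\cD(A)$, and
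\[
2(A-\la)R=1+\la+(1-\la)Z .
\]
Therefore $A-\la$ maps $R\cL$ bijectively onto $\cL$, with bounded inverse, when $\Re\la>0$.

It remains to examine the domain. Let $t\to\infty$ through the values in \eqref{R}. Suppose that $u_t\in\cL\cap\cD(A)$ and that $(A-t)u_t=f$ does not depend on $t$. Then $u_t\to0$ and $Au_t$ is bounded. Since $A$ is closed, $Au_t\rightharpoonup0$, that is,
\begin{equation}\label{weak}
-tu_t\rightharpoonup f .
\end{equation}
Applied to $f\in\cL$, this shows that $\cL\cap\cD(A)$ is dense in $\cL$. Now let $v\in\cL\cap\cD(A)$ and write $Av=x+f$ with $x\in\cL$, $f\in\cH^-$. Solve $(A-t)w_t=x-tv$ in $R\cL$ and apply \eqref{weak} to $u_t=v-w_t$. We get $f\in\cL\cap\cH^-=\{0\}$, so $\cL$ is invariant. Finally, $v-R(A-1)v$ is a nonnegative vector in $\ker(A-1)$ and must vanish. Hence $\cL\cap\cD(A)=R\cL$.
\end{proof}

When \eqref{R} fails we use a different construction, which gives no information on the spectrum.

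\begin{lem}\label{l3}
Let $A$ be $m$-dissipative. Suppose that $w_n\to0$ and $v_n\to0$, that the sequences $Aw_n$ and $A^cv_n$ are bounded, and that
\[
[Aw_n,Aw_n]\to1,\qquad [A^cv_n,A^cv_n]\to-1 .
\]
Then $A$ has a maximal nonnegative invariant subspace.
\end{lem}

\begin{proof}
Both $Aw_n$ and $A^cv_n$ tend weakly to zero; in particular $\dim\cH^\pm=\infty$. Call a pair $(M,N)$ of finite-dimensional subspaces \emph{admissible} if $M$ is positive, $N$ is negative, $M\,[\perp]\,N$, and
\[
A(M\cap\cD(A))\subset M,\qquad A^c(N\cap\cD(A^c))\subset N .
\]
Let $x\,[\perp]\,N$ and let $M+\C x$ be positive. We claim that there is an admissible pair $(M',N)$ such that $M'\supset M$ and $M'\cap\cD(A)$ contains a vector as close to $x$ as we wish. Adding to $x$, if necessary, a small positive vector from $(M+N)^{[\perp]}$, we may assume $x\notin M$.

The space $\cD_N=\{u\in\cD(A):u,Au\in N^{[\perp]}\}$ is closed and of finite codimension in $\cD(A)$ with the graph norm. After a correction tending to zero in that norm, we may assume $w_n\in\cD_N$. Next, $\cD_N$ is dense in $N^{[\perp]}$. Indeed, if $z\,[\perp]\,\cD_N$, then $[u,z]=[u,n_1]+[Au,n_2]$ on $\cD(A)$ for some $n_1,n_2\in N$. Hence $n_2\in\cD(A^c)$ and $z=n_1+A^cn_2\in N$.

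Choose $u^0\in\cD_N$ close to $x$ and put $u=u^0+sw_n$ with $s>0$. Consider the indefinite Gram matrix of a basis of $M$ followed by $u,Au$. As $n\to\infty$ it tends to the corresponding matrix for $u^0,Au^0$, with $s^2$ added to the last diagonal entry. So it is positive definite if we take first $s$ and then $n$ large. This property survives small changes of $u$ in $\cD_N$.

By such a change we can arrange that $Au\notin M+\cD(A)$. Otherwise $A\cD_N\subset M+\cD(A)$. The closed graph theorem then gives $Aw_n=m_n+g_n$, where $m_n\to0$ in a finite-dimensional complement of $\cD(A)$ and $g_n$ is bounded in the graph norm. For real $s$ we would have
\[
0\ge\Re[A(sw_n+g_n),sw_n+g_n]=s[Aw_n,Aw_n]+\Re[Ag_n,g_n]+o(1),
\]
which cannot hold for all $s$. Now $M'=M+\Lin\{u,Au\}$ proves the claim, because $M'\cap\cD(A)=(M\cap\cD(A))+\C u$. The same argument with $A^c$ and $v_n$ enlarges $N$.

For every $h\in\cH^+$ the claim applies to some $x$ with $P_+x=h$, since $(M,N)$ extends to a canonical decomposition. It also applies to every $x\in M$. Start from the zero pair. Apply the claim, with errors tending to zero, infinitely often to each $h$ in a countable dense set and to each vector of a basis of each $M$ already constructed. At alternate steps do the same for $N$.

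The closed unions $\cL$ of the spaces $M$ and $\cL'$ of the spaces $N$ are maximal nonnegative and maximal nonpositive, so $\cL=\cL'^{[\perp]}$. The set $\cL\cap\cD(A)$ is dense in $\cL$. For $u$ in this set and $v\in N\cap\cD(A^c)$ we have $[Au,v]=[u,A^cv]=0$. These vectors $v$ are dense in $\cL'$, so $Au\in\cL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Condition \eqref{R} does not depend on the canonical decomposition. By Lemma~\ref{l1} we may assume that $b$ is compact. If \eqref{R} holds, Lemma~\ref{l2} applies.

Otherwise there are $t_n\to\infty$ and nonnegative unit vectors $u_n$ with $A(u_n/t_n)-u_n\to0$. Closedness gives $u_n\rightharpoonup0$. Dissipativity gives $[u_n,u_n]\to0$, so $\|P_\pm u_n\|^2\to1/2$. Substituting $u=u_n/t_n$ into \eqref{W}, we get $(W-1)u_n\to0$. Since $bP_-u_n\to0$, it follows that $(a-1)P_+u_n\to0$. As $W$ is a contraction, this yields in turn
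\[
(W-1)P_+u_n\to0,\qquad (W-1)P_-u_n\to0,\qquad (W^*-1)P_-u_n\to0 .
\]
Now $JWJ=1+2(JA-1)^{-1}$ and $(JA)^*=JA^c$. Hence the vectors
\[
w_n=\sqrt2\,(JA-1)^{-1}P_+u_n,\qquad v_n=\sqrt2\,(JA^c-1)^{-1}P_-u_n
\]
satisfy the hypotheses of Lemma~\ref{l3}.
\end{proof}

\begin{rem}\label{r1}
Let us deduce Shkalikov's theorem. Take an $m$-dissipative extension $\widetilde A$ of $A$. Substituting $u\in\cD^-$ into \eqref{W} for $\widetilde A$ gives $b_t=(1-a_t)G(-t)$. By (i) and (iii), $b_t$ is compact and $\|b_t\|\to0$. For nonnegative $u$ the first equation in \eqref{W} gives
\[
2t(1-\|b_t\|)\|u_+\|\le3\|(\widetilde A-t)u\| .
\]
Thus $\ka_n(\widetilde A)\equiv1$ and \eqref{R} holds, so Theorem~\ref{t1} provides $\cL$ for $\widetilde A$.

It is invariant for $\overline A$ as well. In the coordinates $(x_+,y_-)$, the spaces $\cD^-$ and $\cL\cap\cD(\widetilde A)$ are the graphs of $G(-t)$ and $K(1-b_tK)^{-1}a_t$. For large $t$ these graphs span $\cH$. Hence $\cD(\widetilde A)=\cD^-+(\cL\cap\cD(\widetilde A))$, and $P_+(\cL\cap\cD(A))=\cD^+$ is dense.
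\end{rem}

\begin{rem}
A convenient sufficient condition for $\sup\ka_n(A)<\infty$ is
\[
\Re(Au,u)\le C\,|\Re[Au,u]|+\|Vu\|^2,\qquad u\in\cD(A),
\]
with $C\ge1$ and $V$ compact relative to $A$. Indeed, in Step 1 of Lemma~\ref{l1} the form $\|x\|^2+C[x,x]$ then does not increase along $T$, whence $\|q_n\|^2\le(C-1)/(C+1)$.
\end{rem}

\begin{rem}
Condition \eqref{R} cannot be omitted from the assertion on the spectrum. Let $\cH^\pm=L^2(0,1)$ and $Au=-u'$, with $u_+(0)=u_-(0)$ and $u_+(1)=u_-(1)$. Then $JA$ is skew-adjoint with compact resolvent, so $\ka_n(A)\equiv1$. Every $\la$ is an eigenvalue, with the neutral eigenvector $e_\la=(e^{-\la s},e^{-\la s})$. If $\cL$ had the spectral property, $A|_\cL$ would have compact resolvent, and hence a regular point $\mu$ with $\Re\mu<0$. The vector $e_{-\bar\mu}$ is $J$-orthogonal to the range of $A-\mu$, and so to $\cL$. By maximality it lies in $\cL$, a contradiction.
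\end{rem}

\section{Sharpness of the growth condition}

The auxiliary notation of this section is independent of that of Section 2.

\begin{tm}\label{t2}
Let $1<\gamma_1\le\gamma_2\le\cdots$ and $\gamma_n\to\infty$. There is a bounded operator $A=-A^c$ in a separable Krein space, with no maximal nonnegative invariant subspace, whose Cayley transform $U=(A+1)(A-1)^{-1}$ is $J$-unitary and satisfies
\[
\|U^{\pm n}\|\le\gamma_n,\qquad n\ge1 .
\]
In particular, $A$ is $m$-dissipative, satisfies \eqref{R}, and $\ka_n(A)\le\gamma_n$.
\end{tm}

We shall build a tree of commuting projections. An invariant maximal nonnegative subspace would attach to each vertex a random bit with mean close to $1/2$. Each bit would almost always equal the majority of the bits of its children, and this will contradict the zero--one law. Obstructions of this type are known as non-endogeny of recursions on trees \cite{AB}.

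A \emph{block} is a $J$-selfadjoint operator $N$ in a Krein space of finite dimension $d\ge2$ such that $N^d=0\ne N^{d-1}$. Its only invariant subspaces are $V_r(N)=\ker N^r$, $0\le r\le d$. Put $\cR(N)=\Lin\{N,\dots,N^{d-1}\}$. Part (b) of the next lemma adapts the cancellation of power sums described in \cite[Section 3]{Ba}.

\begin{lem}\label{l4}
{\rm(a)} Every block is a limit of $J$-selfadjoint operators with simple real spectrum.

{\rm(b)} Let $d\ge2$ and $\ve>0$. There are a finite-dimensional Krein space $G$, a unit vector $g=Jg$ in $G$, and an operator function
\[
Y(\la)=Y_0+\la Y_1+O(\la^d),
\]
holomorphic near $0$, such that $Y(\la)$ is a block for real $\la$, $\|Y_0\|<\ve$ and $\|Y_1-(\cdot,g)g\|<\ve$.
\end{lem}

\begin{proof}
In dimension $D$ consider the map $\Theta(B)=(\tr B^k)_{k=1}^D$ from $J$-selfadjoint operators to $\mathbb R^D$. It is a submersion at every block $N$, because $1,N,\dots,N^{D-1}$ are linearly independent and the $J$-selfadjoint operators span all operators over $\C$. So the power sums of any $D$ small distinct real numbers are attained near $N$. This proves (a).

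For (b), use Newton's identities to find $z_1,\dots,z_d\in\C$ with $\sum_jz_j^k=-1/(2m)$ for $1\le k\le d$. For a large integer $m$ all $|z_j|<\ve$. Let $G$ have the orthonormal basis $e_j$, $|j|\le md$, with $Je_j=e_{-j}$, and put $g=e_0$. Let $Y_0$ be $\ve/2$ times the shift $e_j\mapsto e_{j+1}$; it is a block. Let $Y_1$ be diagonal, with $1$ at index $0$, the list $z_1,\dots,z_d$ repeated $m$ times at the positive indices, and the conjugate entries at the opposite indices.

Then $Y_1=Y_1^c$ and $\tr Y_1^k=0$ for $1\le k\le d$. By triangularity, $\Theta(Y_0+\la Y_1)=O(\la^d)$. The analytic implicit function theorem gives a correction of order $O(\la^d)$, $J$-selfadjoint for real $\la$, after which $\Theta(Y(\la))=0$. Thus $Y(\la)$ is nilpotent, and it is a block for small real $\la$.
\end{proof}

Let $X$ be a set of $2m$ elements with an involution $i\mapsto-i$ without fixed points. Give $\C^X$ the symmetry $Je_i=e_{-i}$, and let $P_i$ be its coordinate projections. For a Krein space $G$ of dimension $D\ge2$ put $\ell=D^{2m+2}$. For an integer $M\ge m\ell$ put
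\begin{equation}\label{F}
F=(G\otimes\C^X)\oplus\C^{M-mD}\oplus\C^{M-mD},\qquad\dim F=2M .
\end{equation}
The symmetry of $F$ is $J\otimes J$ on the first summand and interchanges the other two.

\begin{lem}\label{l5}
Let $Y$ be a block in $G$, let $\tau>0$, and enumerate $X$ as $i_1,\dots,i_{2m}$ with $i_{2m+1-k}=-i_k$. There is a block $N$ in $F$ such that
\begin{itemize}
\item[(a)] $\dist(Y\otimes P_i,\cR(N))<\tau$ for all $i\in X$, where $Y\otimes P_i$ is extended by zero;
\item[(b)] for each integer $a$ with $|a|\le m$, the space $V_{M+a\ell}(N)$ contains $G\otimes e_{i_k}$ if $k\le m+a$, and is orthogonal to it if $k>m+a$.
\end{itemize}
\end{lem}

\begin{proof}
Let $F_0$ be the sum of the spaces $G\otimes e_{i_k}$, $k\le m$, and the first copy of $\C^{M-mD}$. Then $F=F_0\oplus JF_0$. Denote by $A_1,\dots,A_{2m}$ the operators $Y\otimes P_{i_k}$ and $\sqrt{-1}\,Y\otimes P_{i_k}$, $k\le m$. They commute, and any product of $D$ of them is zero.

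Put $k_b=D^{2m+1}+D^b$ for $1\le b\le2m$. For multi-indices $\nu$ with $|\nu|<D$, the numbers $\nu\cdot k=\sum\nu_bk_b$ are distinct and less than $\ell$. For $|\nu|\ge D$ they exceed $\ell$. Hence in $\C[z]/(z^\ell)$ the monomials $z^{\nu\cdot k}$, $|\nu|<D$, form a basis of a subspace invariant under multiplication by every $z^{k_b}$. Let $v$ be cyclic for $Y$ and let $j\le m$. The map $z^{\nu\cdot k}\mapsto A^\nu(v\otimes e_{i_j})$ sends this subspace onto $G\otimes e_{i_j}$ and intertwines $z^{k_b}$ with $A_b$.

Let $u$ be multiplication by $z$ in $R=\C[z]/(z^M)$, and put $R_a=z^{a\ell}R$. Apply the preceding observation to $R_a/R_{a+1}$ with $j=m-a$, for $0\le a<m$. We obtain a chain of subspaces, invariant under all $u^{k_b}$ and including $R_0,\dots,R_m$, in which one quotient between $R_{a+1}$ and $R_a$ is identified with $G\otimes e_{i_{m-a}}$. On that quotient $u^{k_b}$ acts as $A_b$. Since the $u^{k_b}$ are commuting nilpotents, the rest of the chain can be refined so that they act as zero on all other quotients.

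Choose successive complements in the chain. Identify $R$ with $F_0$ by sending the distinguished complements to the spaces $G\otimes e_{i_j}$ as above, and the others to mutually orthogonal subspaces of $\C^{M-mD}$. Each $u^{k_b}$ is now block triangular with diagonal part $A_b$. Conjugation by an operator that is scalar on each complement preserves the chain and can make all off-diagonal parts arbitrarily small. So we may assume that all $\|u^{k_b}-A_b\|$ are as small as we wish.

Extend $u$ by zero to $F$. Take a unit vector $f\in F_0\ominus uF_0$ and put
\[
N=u+u^c+\eta[\cdot,f]f,\qquad\eta>0 .
\]
This operator is $J$-selfadjoint, and it is triangular with the nilpotent diagonal parts $u$ and $u^c$. It is a block, because $N^{2M-1}=\eta[\cdot,u^{M-1}f]u^{M-1}f\ne0$. For small $\eta$ the powers $N^{k_b}$ are close to the operators $A_b+A_b^c$, that is, to $Y\otimes(P_i+P_{-i})$ and $\sqrt{-1}\,Y\otimes(P_i-P_{-i})$. This gives (a). Assertion (b) follows from $V_{M-a\ell}(N)=R_a$ and $V_{M+a\ell}(N)=R_a^{[\perp]}$, $0\le a\le m$.
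\end{proof}

\subsection*{The construction}
We define inductively the generations $\Sigma_n$ of a rooted tree. Stage $n$ starts with a finite set $\Sigma_n$, a Krein space $G_n$, a unit vector $g_n=Jg_n\in G_n$, and blocks $Y_\sigma$ in $G_n$ for $\sigma\in\Sigma_n$. The set $\Sigma_1$ consists of the root, and the other initial data are arbitrary.

\emph{Step 1: the coordinates.} Put $\alpha_n=2^{-n}/(100|\Sigma_n|)$ and $\delta_1=10^{-3}$. For $n>1$, using the constants of the preceding stage, put
\begin{equation}\label{delta}
\delta_n=\frac{\alpha_{n-1}\theta_{n-1}}{4d_{n-1}^2C_{n-1}}\le10^{-3}.
\end{equation}
Choose an integer $m_n\ge\max(1/\alpha_n,1/\delta_n)$ and set
\[
X_n=\{\pm1,\dots,\pm m_n\}^{\Sigma_n},\qquad \theta_n=\tfrac1{10}|X_n|^{-1/2}.
\]
Thus each vertex has a coordinate of its own. Let $w_n$ be the number $m\ell$ associated above with $G_n$ and $X_n$. Choose $M_n\ge w_n$ so large that, with $d_n=2M_n$,
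\begin{equation}\label{anti}
\mathbb P\bigl(|\xi_1+\dots+\xi_{d_n}-M_n|\le w_n\bigr)\le\alpha_n
\end{equation}
for all independent $\{0,1\}$-valued $\xi_j$ with means in $[1/4,3/4]$. This is possible because each value of the sum has probability at most $\frac1{2\pi}\int_{-\pi}^{\pi}(1-\frac34\sin^2\frac\vartheta2)^{M_n}d\vartheta$.

Define $F_n$ by \eqref{F}. We call the vectors $g_n\otimes e_i$, $i\in X_n$, \emph{slots}, and denote the orthogonal projections onto them by $\Pi_i$. Put
\[
h_n=|X_n|^{-1/2}\sum_ig_n\otimes e_i,\qquad v(i)=|X_n|^{1/2}(v,g_n\otimes e_i)\quad(v\in F_n).
\]
Then $Jh_n=h_n$, $\|h_n\|=1$ and $h_n(i)\equiv1$.

\emph{Step 2: the blocks.} For $\sigma\in\Sigma_n$ order $X_n$ lexicographically, with the coordinate $\sigma$ as the most significant one. Lemma~\ref{l5}, applied to this order and to $Y_\sigma$, gives a block $N_\sigma$ in $F_n$. For $n>1$ the accuracy $\tau=\tau_n$ is specified after \eqref{carry} below.

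\emph{Step 3: the tolerance.} For $v,v'\in F_n$ put
\begin{gather*}
\psi(v,v')=\frac1{|X_n|}\sum_i\min(1,|v(i)|,|v'(i)|),\\
\beta_\sigma(v,v')=\sum_{k=1}^{d_n-1}\frac{|(N_\sigma^kv,v')|}{\|N_\sigma^k\|}.
\end{gather*}
If $\beta_\sigma(v,v')=0$ and $v\in V_r(N_\sigma)\setminus V_{r-1}(N_\sigma)$, then $v'\perp V_{r-1}(N_\sigma)$. By Lemma~\ref{l5}(b), $v(i)v'(i)\ne0$ for at most one $i$. So $\psi\le1/|X_n|\le\delta_n/2$ wherever $\beta_\sigma=0$. Since $\psi\le1$, compactness gives $c_n>0$ such that, for all $\sigma\in\Sigma_n$ and all $v,v'$,
\begin{equation}\label{psi}
\psi(v,v')\le\frac{\delta_n}2+\frac{\delta_n}{12}(1+\|v\|^2+\|v'\|^2)+c_n\beta_\sigma(v,v').
\end{equation}
Choose $0<\ve_n\le1$ with $\ve_n\le\delta_n/(4c_nd_n)$ and, if $n>1$, with $\ve_n\le\ve_{n-1}/(4C_{n-1})$.

\emph{Step 4: the children.} Apply Lemma~\ref{l4}(b) with $d=d_n$ and a small $\ve$ to obtain $G_{n+1}$, $g_{n+1}$ and $Y(\la)$. Then choose a $J$-selfadjoint $\widetilde N_\sigma$ close to $N_\sigma$, with simple real eigenvalues $\la_{\sigma j}$ and spectral projections $E_{\sigma j}$, $1\le j\le d_n$. The symbols $\sigma j$ are the children of $\sigma$; together they form $\Sigma_{n+1}$. Put
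\[
Y_{\sigma j}=Y(\la_{\sigma j}),\qquad C_n=\max_\sigma\sum_j\|E_{\sigma j}\|,\qquad p=(\cdot,g_{n+1})g_{n+1}.
\]
As $\widetilde N_\sigma\to N_\sigma$, Cauchy's formula on a small fixed circle and the equality $N_\sigma^{d_n}=0$ give
\[
\sum_jE_{\sigma j}\otimes Y_{\sigma j}
=\frac1{2\pi i}\oint(\la-\widetilde N_\sigma)^{-1}\otimes Y(\la)\,d\la
\longrightarrow 1\otimes Y_0+N_\sigma\otimes Y_1 .
\]
The limit is within $\ve(1+\|N_\sigma\|)$ of $N_\sigma\otimes p$.

The polynomials $\varphi$ with $\deg\varphi<d_n$, $\varphi(0)=0$ and $\|\varphi(N_\sigma)\|\le1$ form a compact set. Choosing first $\ve$ and then $\widetilde N_\sigma$, we can therefore ensure that, for all these $\varphi$,
\begin{gather}
\|\varphi(N_\sigma)-\varphi(\widetilde N_\sigma)\|\le\ve_n,\label{base}\\
\Bigl\|\varphi(N_\sigma)\otimes p-\sum_jE_{\sigma j}\otimes\varphi(Y_{\sigma j})\Bigr\|\le\ve_n/4.\label{pre}
\end{gather}
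We also require that every $r$-dimensional invariant subspace $V$ of $\widetilde N_\sigma$ satisfy
\begin{equation}\label{flag}
\|P_V-P_{V_r(N_\sigma)}\|\le\theta_n ,
\end{equation}
where $P_V$ is the orthogonal projection onto $V$. This holds for $\widetilde N_\sigma$ close to $N_\sigma$, because limits of such subspaces are $N_\sigma$-invariant. Stage $n$ is now complete.

It remains to specify $\tau_{n+1}$, which is chosen when $X_{n+1}$ is known. Let $A_i=\varphi_i(N_\sigma)$, $i\in X_{n+1}$, lie in the unit ball of $\cR(N_\sigma)$. By \eqref{pre} and the orthogonality of the $P_i$, the operator $\sum_iA_i\otimes\Pi_i$ is within $\ve_n/4$ of
\[
\sum_jE_{\sigma j}\otimes\sum_i\varphi_i(Y_{\sigma j}\otimes P_i).
\]
Replace each $Y_{\sigma j}\otimes P_i$ by its approximant from Lemma~\ref{l5}(a). We take $\tau_{n+1}$ so small that, for all $\sigma$ and all $(A_i)$, this gives $B_j\in\cR(N_{\sigma j})$ with
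\begin{equation}\label{carry}
\Bigl\|\sum_iA_i\otimes\Pi_i-\sum_jE_{\sigma j}\otimes B_j\Bigr\|\le\ve_n/2 .
\end{equation}
Restricting to the range of $E_{\sigma j}\otimes1$, we see that $\|B_j\|\le2$.

\subsection*{Invariant subspaces of the tree}
Let $\cH_n=\bigotimes_{k\ge n}(F_k,h_k)$ be the infinite Hilbert tensor product with reference vector $\Omega=\bigotimes h_k$. The product of the symmetries makes it a Krein space. Give $S_n=\prod_{k\ge n}X_k$ the product $\mathbb P$ of the uniform probability measures.

The tensor product of the spans of the slots is a subspace of $\cH_n$, which we identify with $L^2(S_n)$. On it $\Omega=1$ and $(Jx)(s)=x(-s)$. For $x\in\cH_n$, let $x(\cdot)$ be its orthogonal projection onto $L^2(S_n)$. Let $x[\cdot]$ be its orthogonal projection onto $F_n\otimes L^2(S_{n+1})$, regarded as an $F_n$-valued function. Thus $x(i,s)=x[s](i)$.

For $\sigma\in\Sigma_n$ let $\cA_\sigma$ be the linear span of the projections
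\[
E_{\sigma j_1}\otimes E_{\sigma j_1j_2}\otimes\dots\otimes E_{\sigma j_1\dots j_k}\otimes1,\qquad k\ge1,
\]
in $\cH_n$. They commute and are $J$-selfadjoint, and $\cA_\sigma=\sum_jE_{\sigma j}\otimes\cA_{\sigma j}$. The induction in the next proof is modelled on \cite[Lemma 2.3]{Ba}.

\begin{lem}\label{l6}
Let $\sigma\in\Sigma_n$ and let $\cL$ be an $\cA_\sigma$-invariant subspace. If $x\in\cL$ and $x'\in\cL^\perp$ have norms at most $1$, then
\[
\int_{S_n}\min(1,|x(\cdot)|,|x'(\cdot)|)\,d\mathbb P\le\delta_n .
\]
\end{lem}

\begin{proof}
For $s\in X_{n+1}\times\dots\times X_{n+k}$ let $\Pi_s$ be the tensor product of the corresponding slot projections. We claim that, for any $A(s)$ in the unit ball of $\cR(N_\sigma)$,
\[
\dist\Bigl(\sum_sA(s)\otimes\Pi_s\otimes1,\ \cA_\sigma\Bigr)\le\ve_n .
\]
We use induction on $k$, for all vertices at once. For $k=0$ this is \eqref{base}. For $k>0$ write $s=(i,s')$ and apply \eqref{carry} for each $s'$. As the $\Pi_{s'}$ are mutually orthogonal, our operator is within $\ve_n/2$ of
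\[
\sum_jE_{\sigma j}\otimes\sum_{s'}B_j(s')\otimes\Pi_{s'}\otimes1,\qquad\|B_j(s')\|\le2 .
\]
By induction, the latter is at distance at most $2C_n\ve_{n+1}\le\ve_n/2$ from $\cA_\sigma$. This proves the claim.

Keep a function $A(s)$ of finitely many coordinates fixed and let $k\to\infty$. Since $(\cA_\sigma x,x')=0$, we get
\[
\Bigl|\int_{S_{n+1}}(A(s)x[s],x'[s])\,d\mathbb P\Bigr|\le\ve_n .
\]
By approximation this holds for all measurable $A(s)$ with values in the unit ball of $\cR(N_\sigma)$. Taking normalized powers of $N_\sigma$ with suitable unimodular factors gives $\int\beta_\sigma(x[s],x'[s])\,d\mathbb P\le d_n\ve_n$. Now integrate \eqref{psi}.
\end{proof}

\begin{lem}\label{l7}
No maximal nonnegative subspace of $\cH_1$ is invariant under the algebra $\cA_{\rm root}$.
\end{lem}

\begin{proof}
Suppose that $\cL_{\rm root}$ is such a subspace. Let $f_{\sigma j}$ and $f'_{\sigma j}$ be unit vectors spanning the ranges of $E_{\sigma j}$ and $E_{\sigma j}^*$. Inductively we obtain $\cA_\sigma$-invariant subspaces $\cL_\sigma\subset\cH_n$, $\sigma\in\Sigma_n$, with
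\begin{equation}\label{split}
\cL_\sigma=\sum_jf_{\sigma j}\otimes\cL_{\sigma j},\qquad
\cL_\sigma^\perp=\sum_jf'_{\sigma j}\otimes\cL_{\sigma j}^\perp .
\end{equation}
The vectors $f_{\sigma j}$ are mutually $J$-orthogonal and not neutral. Hence every $\cL_\sigma$ is maximal nonnegative or maximal nonpositive. Let $P_\sigma$ be the orthogonal projection onto $\cL_\sigma$, and let $\xi_\sigma$ be the indicator of the set $\{|(P_\sigma\Omega)(\cdot)|>1/2\}\subset S_n$. Apply Lemma~\ref{l6} with one of the two vectors equal to $\Omega-P_\sigma\Omega$ or $P_\sigma\Omega$. For $x\in\cL_\sigma$ and $x'\in\cL_\sigma^\perp$ of norm at most $1$ it gives
\begin{equation}\label{supp}
\int_{\xi_\sigma=0}\min(\tfrac12,|x|)\,d\mathbb P\le\delta_n,\qquad
\int_{\xi_\sigma=1}\min(\tfrac12,|x'|)\,d\mathbb P\le\delta_n .
\end{equation}

\emph{Step 1: the means.} Let $\omega$ be a unimodular function on $S_n$, and put $z=P_\sigma\omega-\xi_\sigma\omega\in\cH_n$. By \eqref{supp}, $\int\min(\frac12,|z|)\,d\mathbb P\le2\delta_n$. In particular $\mathbb P(|z|>\frac12)\le4\delta_n$. Both $P_\sigma\omega$ and $\xi_\sigma\omega$ are at distance $1/2$ from $\omega/2$, so
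\[
\|z\|^2=-2\Re\bigl(z,(\xi_\sigma-\tfrac12)\omega\bigr)\le\int|z|\,d\mathbb P\le2\delta_n+2\sqrt{\delta_n}\,\|z\| .
\]
Hence $|(P_\sigma\omega,\omega)-\mathbb E\xi_\sigma|\le\|z\|\le3\sqrt{\delta_n}\le1/8$.

If $\cL_\sigma$ is maximal nonnegative, it is the graph of a contraction. Then $(P_\sigma\omega,\omega)\ge1/2$ when $J\omega=\omega$, and $(P_\sigma\omega,\omega)\le1/2$ when $J\omega=-\omega$. In the nonpositive case these inequalities are reversed. Taking for $\omega$ the constant $1$ and the sign of one coordinate, we get
\begin{equation}\label{mean}
|\mathbb E\xi_\sigma-\tfrac12|\le\tfrac18 .
\end{equation}

\emph{Step 2: a recursion.} Put $x=P_\sigma\Omega$ and $x'=\Omega-x$. By \eqref{split}, $x=\sum f_{\sigma j}\otimes x_j$ and $x'=\sum f'_{\sigma j}\otimes x_j'$, where $x_j\in\cL_{\sigma j}$ and $x_j'\in\cL_{\sigma j}^\perp$ have norms at most $C_n$. Apply \eqref{supp} to the children. Outside a set of $s\in S_{n+1}$ of measure at most $2d_n^2C_n\delta_{n+1}/\theta_n=\alpha_n/2$, we have for all $j$
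\[
|x_j(s)|\le\theta_n/d_n\ \text{ if }\xi_{\sigma j}(s)=0,\qquad
|x_j'(s)|\le\theta_n/d_n\ \text{ if }\xi_{\sigma j}(s)=1 .
\]
For such $s$ put $V=\Lin\{f_{\sigma j}:\xi_{\sigma j}(s)=1\}$ and $r=\dim V=\sum_j\xi_{\sigma j}(s)$. Then $x[s]$ is within $\theta_n$ of $V$, and $x'[s]=h_n-x[s]$ is within $\theta_n$ of $V^\perp$. Together with \eqref{flag} this gives
\[
\|x[s]-P_{V_r(N_\sigma)}h_n\|\le3\theta_n=\tfrac3{10}|X_n|^{-1/2}.
\]
So $\xi_\sigma(i,s)=1$ if the slot $i$ lies in $V_r(N_\sigma)$, and $\xi_\sigma(i,s)=0$ if it is orthogonal to $V_r(N_\sigma)$.

Denote by $\eta_\sigma$ the coordinate of $X_n$ belonging to $\sigma$. All the $\eta_\sigma$ are independent random variables on $S_1$. Put $\Gamma_\sigma(k,r)=1$ if all slots with $\eta_\sigma=k$ lie in $V_r(N_\sigma)$, and $\Gamma_\sigma(k,r)=0$ otherwise. Fix $r$. By Lemma~\ref{l5}(b) and the choice of the order, for all but at most one of the $2m_n$ values of $k$, these slots either all lie in $V_r(N_\sigma)$ or are all orthogonal to it. Therefore
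\begin{equation}\label{rec}
\xi_\sigma=\Gamma_\sigma\Bigl(\eta_\sigma,\sum_j\xi_{\sigma j}\Bigr)
\quad\text{with probability at least }1-\alpha_n .
\end{equation}
Lemma~\ref{l5}(b) also shows that
\begin{equation}\label{maj}
\Gamma_\sigma(k,r)=1\ \text{ for }r\ge M_n+w_n,\qquad
\Gamma_\sigma(k,r)=0\ \text{ for }r\le M_n-w_n .
\end{equation}

\emph{Step 3: independence.} We first make \eqref{rec} exact. Start from the values $\xi_\sigma$ on $\Sigma_k$ and compute values on the earlier generations by the recursion. Passing from $k$ to $k+1$ changes any of these values with probability at most $|\Sigma_k|\alpha_k=2^{-k}/100$. So they stabilize almost surely, to an exact solution $\widehat\xi_\sigma$ of the recursion with $\mathbb P(\widehat\xi_\sigma\ne\xi_\sigma)\le1/100$. For $\sigma\in\Sigma_n$, the variable $\widehat\xi_\sigma$ is still a function on $S_n$.

Iterating the recursion, we see that for every $k$ the variable $\widehat\xi_\sigma$ is determined by the coordinates of $\sigma$ and its descendants, together with the coordinates of generations $\ge k$. Fix the former and apply Kolmogorov's zero--one law to the remaining coordinates. It follows that $\widehat\xi_\sigma$ almost surely depends only on the coordinates of $\sigma$ and its descendants. Consequently the variables $\widehat\xi_{\sigma j}$, $1\le j\le d_n$, are independent.

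\emph{Step 4: the contradiction.} By \eqref{mean} their means lie in $[1/4,3/4]$. Hence \eqref{anti} and \eqref{maj} show that, with probability at least $1-\alpha_n$, the variable $\widehat\xi_\sigma$ equals the indicator of $\{\sum_j\widehat\xi_{\sigma j}>M_n\}$. Apply the correction of Step 3 to this new recursion. We get an exact solution $\zeta_\sigma$, where $\zeta_\sigma$ is a function on $S_n$ for $\sigma\in\Sigma_n$, and
\[
|\mathbb E\zeta_{\rm root}-\tfrac12|\le\tfrac18+\tfrac2{100}.
\]
The new recursion does not involve the $\eta_\sigma$. So $\zeta_{\rm root}$ is a function on $S_n$ for every $n$. By the zero--one law its mean is $0$ or $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For $\sigma\in\Sigma_n$ let $\mathbf E_\sigma\in\cA_{\rm root}$ be the product projection along the path to $\sigma$, with $\mathbf E_{\rm root}=1$. Put $K_n=\sum_{\sigma\in\Sigma_n}\|\mathbf E_\sigma\|$. Choose $1=k_1<k_2<\cdots$ with $\gamma_{k_n}\ge\gamma_1K_n$.

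Let $B_n=\sum_{\sigma\in\Sigma_n}\mu_\sigma\mathbf E_\sigma$, where $\mu_{\rm root}=0$ and the numbers $\mu_\sigma$ are real and distinct within each generation. Choose them successively, with the values at the children very close to the value at the parent. We can then ensure that $B_n$ converges in norm to a $J$-selfadjoint operator $B$, that
\[
\|B-B_n\|\le\min(1,\log\gamma_1)/k_{n+1},
\]
and that $\|B-B_n\|$ is less than half of every distance between the $\mu_\sigma$, $\sigma\in\Sigma_n$.

All these operators commute. For $k_n\le|k|<k_{n+1}$ we therefore have
\[
\|e^{ikB}\|\le K_ne^{|k|\,\|B-B_n\|}\le K_n\gamma_1\le\gamma_{|k|}.
\]
The spectra of $B$ on the ranges of the $\mathbf E_\sigma$, $\sigma\in\Sigma_n$, lie in disjoint closed discs. By Runge's theorem, each $\mathbf E_\sigma$ is a norm limit of polynomials in $B$.

Finally, $\|B\|\le1$. Put $A=i\tan(B/2)$. Then $A=-A^c$, $\|A\|<1$, and $U=-e^{iB}$. The operator $B=2\arctan(-iA)$ is a norm limit of polynomials in $A$. Hence every $A$-invariant subspace is $\cA_{\rm root}$-invariant, and by Lemma~\ref{l7} it is not maximal nonnegative.
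\end{proof}

Theorems \ref{t1} and \ref{t2} together prove the Main Theorem.

\begin{rem}
The supremum in Theorem~\ref{t1} cannot be replaced by a lower limit either. In the last proof take all $\mu_\sigma\in2\pi\mathbb Q$, choose $l_n\ge n$ with $e^{il_nB_n}=1$, and require also $\|B-B_n\|\le1/(nl_n)$. Then $\liminf_n\ka_n(A)=1$.
\end{rem}

\end{document}
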